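\documentclass[12pt,reqno]{article}
\usepackage{a4,amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{defin}[theor]{Definition}
\newtheorem{conj}[theor]{Conjecture}

\def\beginProof{\par{\bf Proof. }}
\def\endProof{\ ${\bf Q.E.D.}$\par}
\def\mR{\mathbb R}\def\mZ{\mathbb Z}\def\mQ{\mathbb Q}
\def\mC{\mathbb C}\def\mT{\mathbb T}
\def\fH{{\mathfrak H}}\def\CA{{\cal A}}\def\CO{{\cal O}}
\def\Sp{{\rm Sp}}\def\Im{{\rm Im}\,}\def\Re{{\rm Re}\,}
\def\adeg{\widehat{\rm deg}\,}\def\ac{\widehat{\rm c}_1}
\def\tr{{\rm tr}}\def\vol{{\rm vol}}
\def\tp#1{{}^{\rm t}#1}

\begin{document}

\title{Theta divisors, heights and Siegel modular forms\\ of slope close to $8+4/g$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We attach to a smooth theta divisor in dimension $g$ a homologically trivial
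cycle of codimension $g$ and we compute its Beilinson--Bloch height. The
archimedean term of the formula is a plurisubharmonic function on Siegel space.
With it we construct cusp forms, of slope arbitrarily close to $8+4/g$, which do
not vanish at a prescribed Hodge generic point or at a prescribed Jacobian. The
constant is optimal. The sharp slope inequality of Cornalba--Harris and Xiao thus
extends from curves to Hodge generic abelian varieties.
\end{abstract}

\parindent=0pt
\parskip=5pt

\section{Introduction}

This text determines how fast a Siegel modular form can vanish at the boundary
of moduli space without vanishing at a prescribed point, for all points outside
finitely many proper special subvarieties.

Let $g\geqslant 2$ and let $f=\sum_S a(S)e^{2\pi i\,\tr(S\tau)}$ be a non-zero cusp
form of weight $k$ for $\Sp_{2g}(\mZ)$. Its {\it order} is
$\mu(f):=\min\{S_{11}\,:\,a(S)\neq 0\}$ and its {\it slope} is $k/\mu(f)$. For a
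point $\tau$ of Siegel space, let $s(\tau)$ be the infimum of the slopes of the
cusp forms which do not vanish at $\tau$. An upper bound for $s(\tau)$ bounds
the degenerations of an abelian variety in terms of its height.

Weissauer proved in \cite{We} that $s(\tau)\leqslant 12$ everywhere (see also
\cite{SB}). At a general point $s(\tau)$ is much smaller when $g$ is large (see
\cite{Gr}, \cite{BG}). Yoshikawa's form \cite{Yo} and Igusa's product of even theta
constants, whose arithmetic origin is explained by Maillot and R\"ossler in
\cite{MR}, have slopes $6+12/(g+1)$ and $8+2^{3-g}$. However, the first vanishes as
soon as the theta divisor is singular, and the second as soon as a theta constant
vanishes. In the other direction, it goes back to Igusa \cite{Ig} that
$s(\tau)\geqslant 8+4/g$ at every hyperelliptic Jacobian (see \cite{Po} and
\cite[Introduction]{PY2}). We prove three results.

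The main one (Theorem \ref{thmain}) is the inequality
$$
s(\tau)\leqslant 8+{4\over g}
$$
at every Hodge generic point and at the Jacobian of every smooth curve, however
singular the theta divisor may be. There is therefore equality at all
hyperelliptic Jacobians. Some hypothesis is needed, since $s(\tau)=12$ at a
polarised product with an elliptic factor.

The second (Corollaries \ref{corgeo} and \ref{corari}) is the resulting slope
inequality $g\,\delta\leqslant(8g+4)\lambda$ for families of such abelian varieties,
together with a version over number fields. For families of curves this
inequality is due to Cornalba--Harris \cite{CH} and Xiao \cite{Xi}, and it was
refined by Moriwaki \cite{Mo}.

The third (Theorem \ref{thheight}) explains where the other two come from. A smooth
theta divisor $\Theta\subset A$ gives rise to a homologically trivial cycle of
codimension $g$ on $\Theta\times A$. In the arithmetic setting of \cite{MR} we
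express its height by the Faltings height of $A$ and a spectral invariant of
$\Theta$. Unlike the analytic torsion, this invariant stays bounded when
$\Theta$ degenerates to a Hodge generic or Jacobian theta divisor.

Our model is the Ceresa cycle of a curve. Its height was computed by Zhang
\cite{Zh}, and the archimedean term is governed by the invariant of Kawazumi
\cite{Ka} and Zhang. Its relation to the class $(8g+4)\lambda-g\delta$ is due to
Hain and Reed \cite{HR}. The idea of deducing slope inequalities from the
semipositivity of an archimedean height pairing is Hain's \cite{Ha}. Wilms
\cite{Wi} has extended the Kawazumi--Zhang invariant to abelian varieties by a
different construction.

In the appendix we state a conjectural extension of the main result to all
indecomposable principally polarised abelian varieties. It is not used in the text.

We take for granted the K\"ahler identities and the Hodge--Riemann relations.
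Section 3 also uses the arithmetic intersection theory of \cite{GS}; the later
sections do not depend on it. We write $d^c=i(\bar\partial-\partial)$, so that
$dd^c=2i\partial\bar\partial$ and, on a K\"ahler manifold, $d^*=[\Lambda,d^c]$.

\section{The energy of a theta divisor}

Let $\fH$ be the Siegel space of degree $g$. For $\tau\in\fH$ we write $Y:=\Im\tau$.
Let $\mT:=\mR^{2g}/\mZ^{2g}$, with coordinates $(a,b)$. The formula $z=\tau a+b$
identifies $\mT$ with $A_\tau:=\mC^g/(\tau\mZ^g+\mZ^g)$, and $\fH\times\mT$ with
the universal family.

The components of $\tau\,da+db=dz-d\tau\,a$ are of type $(1,0)$ on $\fH\times\mT$.
Hence a constant form on $\mT$ which is of type $(p,p)$ on every $A_\tau$ is of type
$(p,p)$ on $\fH\times\mT$. The same holds for $\mT\times\mT$. This applies to
$$
\nu:=\sum_j db_j\wedge da_j,
$$
which restricts on $A_\tau$ to the K\"ahler form
${i\over 2}\sum (Y^{-1})_{jk}\,dz_j\wedge d\bar z_k$. All subvarieties of $A_\tau$
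carry the induced metric. The form $\vol:=\nu^g/g!$ has integral $1$.

The absolute value of
$$
\theta[a,b](\tau):=\sum_{n\in\mZ^g}
\exp\big(\pi i\,\tp{(n+a)}\tau(n+a)+2\pi i\,\tp{(n+a)}b\big)
$$
is a function on $\fH\times\mT$. It equals $e^{-\pi\,\tp{a}Ya}|\theta(z,\tau)|$, where
$\theta(z,\tau)$ is Riemann's theta function. Its zero set is the universal theta
divisor $h:\Theta\to\fH$, and the Poincar\'e--Lelong formula reads
\begin{equation}
{1\over 2\pi}dd^c\log|\theta[a,b]|=\delta_\Theta-\nu.
\label{PL}
\end{equation}
Let $\fH^\circ$ be the set of $\tau$ for which $\Theta_\tau$ is smooth. Its
complement is a proper analytic subset \cite{AM}.

Let $P$ be the space of real constant $g$-forms $\xi$ on $\mT$ with
$\nu\wedge\xi=0$. It is the primitive part of $H^g(A_\tau,\mR)$, and its dimension is
$$
N:=\binom{2g}{g}-\binom{2g}{g-2}.
$$

\begin{defin}
The point $\tau$, or the polarised variety $A_\tau$, is called {\rm admissible} if
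the restriction map $P\to H^g(\Theta_\tau,\mR)$ is zero.
\end{defin}

\begin{lemma}
The point $\tau$ is admissible in each of the following cases:

{\rm (i)} $\Theta_\tau$ is smooth, or more generally a rational homology manifold;

{\rm (ii)} $A_\tau$ is Hodge generic, that is, its Mumford--Tate group is
${\rm GSp}_{2g}$;

{\rm (iii)} $A_\tau$ is the Jacobian of a smooth curve.
\label{lemadm}
\end{lemma}
\beginProof
(i) By the Lefschetz theorem, every class in $H^{g-2}(\Theta_\tau)$ comes from a
class $\zeta$ on $A_\tau$. We have
$\int_{\Theta_\tau}\xi\wedge\zeta=\int_{A_\tau}\nu\wedge\xi\wedge\zeta=0$ for
$\xi\in P$, and we conclude by Poincar\'e duality.

(ii) The restriction map is a morphism of mixed Hodge structures, and
$F^gH^g(\Theta_\tau)=0$ because $\dim\Theta_\tau<g$ \cite[Th. 8.2.4]{De}. Its kernel on $P$ is
thus a rational Hodge substructure whose complexification contains $H^{g,0}$.
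Since $P$ is an irreducible representation of ${\rm GSp}_{2g}$, the kernel is $P$.

(iii) Let $C$ be the curve. Up to translation, $\Theta_\tau$ is the image of the
sum map $C^{g-1}\to A_\tau$. By \cite[Prop. 8.2.7]{De}, a class on $A_\tau$ vanishes on
this image if it vanishes on $C^{g-1}$. Every K\"unneth component of
$H^g(C^{g-1})$ has a factor $H^2(C)$. The corresponding component of the pull-back
of $\xi$ therefore involves a contraction of the alternating tensor $\xi$ with the
intersection form of $C$. Such contractions vanish, since $\xi$ is primitive.
\endProof

Let $\tau\in\fH^\circ$ and let $G$ be the Green operator of the Hodge Laplacian
$dd^*+d^*d$ of $\Theta_\tau$. Every $\xi\in P$ is exact on $\Theta_\tau$, and
$d^*G\xi$ is its primitive of least $L^2$-norm. Thus
\begin{equation}
e_\tau(\xi):=\langle\xi,G\xi\rangle_{L^2(\Theta_\tau)}
=\min\big\{\Vert\alpha\Vert^2_{L^2(\Theta_\tau)}\ :\ d\alpha=\xi|_{\Theta_\tau}\big\}
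\label{defe}
\end{equation}
is a non-negative quadratic form on $P$. We call {\it energy} its trace
$$
E(\tau):=\sum_{i=1}^N e_\tau(\xi_i),
$$
where $(\xi_i)$ is a basis of $P$ which is orthonormal for the metric of $A_\tau$.
For $g=2$ this is a constant multiple of the Kawazumi--Zhang invariant.

\begin{lemma}
If $\tau_0\in\fH$ is admissible, then $E$ is bounded on the intersection of
$\fH^\circ$ with a neighbourhood of $\tau_0$.
\label{lembounded}
\end{lemma}
\beginProof
The compact analytic set $\Theta_{\tau_0}$ is a deformation retract of an open
neighbourhood $U\subset\mT$. Each element $\xi$ of a fixed basis of $P$ can therefore
be written $d\alpha$ on $U$, with $\alpha$ smooth. Let $U'\subset U$ be a compact
neighbourhood of $\Theta_{\tau_0}$. For $\tau$ close to $\tau_0$ we have
$\Theta_\tau\subset U'$, and $\alpha$ is bounded on $U'$ for the metric of $A_\tau$,
uniformly in $\tau$. The volume of $\Theta_\tau$ is $g$. So (\ref{defe}) bounds
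$e_\tau(\xi)$. The lemma follows, because the scalar product on $P$ depends
continuously on $\tau$.
\endProof

The next lemma is a form of the semipositivity of the biextension metric (cf.
\cite[Sec. 13]{Ha}). We give a direct proof.

\begin{lemma}
Let $\varphi:X\to B$ be a proper holomorphic submersion of relative dimension $2p-1$.
Let $L$ be a closed real $(1,1)$-form on $X$ which is positive on the fibres. Let
$\Omega$ be a closed real $(p,p)$-form on $X$ which is exact on the fibres and
satisfies $L\wedge\Omega=0$. Let ${\cal E}$ be the function
$\langle\Omega,G\Omega\rangle_{L^2}$ on $B$, computed on the fibres with the metric $L$.
Then ${\cal E}$ is smooth and
$$
(-1)^p\varphi_*(\Omega^2)-dd^c{\cal E}\geqslant 0.
$$
\label{lemcurv}
\end{lemma}
\beginProof
On a fibre, $\Omega$ has degree one more than the dimension and is killed by $L$.
Hence $\Omega=L\wedge\beta$, where $\beta=\Lambda\Omega$ is primitive of type
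$(p-1,p-1)$, and $*\beta=(-1)^{p-1}\Omega$. Put $\eta:=-G\beta$ and $\zeta:=-G\eta$.
The operator $G$ commutes with $L,\Lambda,d,d^c$, and $d^*=[\Lambda,d^c]$. Also
$\langle\Omega,G\Omega\rangle=\langle\beta,G\beta\rangle$. We obtain on each fibre
\begin{equation}
dd^c\eta=dd^*G\Omega=\Omega,\qquad
\int\eta\wedge\Omega=(-1)^p{\cal E},\qquad
L\wedge\eta=-G\Omega=dd^c\zeta.
\label{eqeta}
\end{equation}
The Betti numbers of the fibres are locally constant, so $G$ varies smoothly. Thus
${\cal E}$ is smooth, and $\eta,\zeta$ extend to smooth real $(p-1,p-1)$-forms on $X$.

The closed form $\Omega_0:=\Omega-dd^c\eta$ vanishes on the fibres. Since
$\Omega_0^2=\Omega^2-dd^c(\eta\wedge(\Omega+\Omega_0))$, we have
$$
(-1)^p\varphi_*(\Omega_0^2)=(-1)^p\varphi_*(\Omega^2)-dd^c{\cal E}.
$$
To show that the left-hand side is non-negative, we may assume that $B$ is a disc
with coordinate $t$. Let $v$ be a smooth lift of $\partial/\partial t$ of type $(1,0)$.
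We can write
$$
\Omega_0=dt\wedge\chi+d\bar t\wedge\bar\chi+dt\wedge d\bar t\wedge\chi',
$$
with $\chi$ of type $(p-1,p)$. Contracting $d\Omega_0=0$ with $v$ shows that
$\chi$ is closed on the fibres.

We claim that its class is primitive. By (\ref{eqeta}) the form
$L\wedge\eta-dd^c\zeta$ vanishes on the fibres, so it can be written
$dt\wedge\rho_1+d\bar t\wedge\rho_2$. Therefore
$$
L\wedge\Omega_0=-dd^c(L\wedge\eta)=-dt\wedge dd^c\rho_1-d\bar t\wedge dd^c\rho_2.
$$
Contracting with $v$ gives $L\wedge\chi=-dd^c\rho_1$ on the fibres, which proves the
claim. Finally
$$
(-1)^p\varphi_*(\Omega_0^2)=2\Big((-1)^p\,i\int\chi\wedge\bar\chi\Big)\,i\,dt\wedge d\bar t,
$$
and the bracket is non-negative by the Hodge--Riemann relations.
\endProof

We apply this to the family $X$ of the varieties $\Theta_\tau\times A_\tau$ over
$\fH^\circ$, with $p=g$ and $L=p_1^*\nu+p_2^*\nu$. Here $p_1,p_2$ are the projections
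of $\mT\times\mT$. The Hodge star of $A_\tau$ preserves $P$, and we take
$$
\Omega:=\sum_{i=1}^N p_1^*\xi_i\wedge p_2^*(*\xi_i).
$$
The basis $(*\xi_i)$ is dual to $(\xi_i)$ for the pairing $\int_\mT\xi\wedge\xi'$ on $P$.
Hence $\Omega$ does not depend on $\tau$, and it is rational and invariant under the
symplectic group. It is of type $(g,g)$ on every fibre, and therefore on the total
space. It is killed by $L$, and it is exact on $\Theta_\tau\times A_\tau$.

The forms $*\xi_i$ are harmonic and orthonormal on $A_\tau$, so ${\cal E}=E$. Moreover
$\xi_i\wedge\xi_j=*\xi_i\wedge*\xi_j=\langle*\xi_i,\xi_j\rangle\,\vol$, whence
\begin{equation}
(-1)^g\Omega^2=\sum_{i,j}\langle*\xi_i,\xi_j\rangle^2\,p_1^*\vol\wedge p_2^*\vol
=N\,p_1^*\vol\wedge p_2^*\vol.
\label{eqsquare}
\end{equation}
Lemma \ref{lemcurv} thus says that $N\,h_*(\vol)-dd^cE\geqslant 0$ on $\fH^\circ$.

Now consider the mean value
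$$
u(\tau):=\int_\mT\log|\theta[a,b](\tau)|\ \vol.
$$
It is a continuous analogue of the products of theta constants used in \cite{We}.
It is finite at every point of $\fH$, and it is plurisubharmonic as an average of
plurisubharmonic functions. We multiply (\ref{PL}) by $\vol$ and integrate over $\mT$. As
$\nu^{g+1}=0$, we get $dd^cu=2\pi\,h_*(\vol)$. Hence
$$
\Psi:=u-{2\pi\over N}E
$$
is plurisubharmonic on $\fH^\circ$.

Since $\Psi\leqslant u$, it is locally bounded above on $\fH$, so it has a unique
plurisubharmonic extension to $\fH$. Near an admissible point, Lemma
\ref{lembounded} gives $\Psi\geqslant u-{\rm const}$ almost everywhere. An inequality
between plurisubharmonic functions which holds almost everywhere holds everywhere.
So $\Psi$ is finite at that point.

Lastly, for $\gamma\in\Sp_{2g}(\mZ)$ the isomorphism $A_\tau\simeq A_{\gamma\tau}$ is an
isometry. By the theta transformation formula, it preserves the function
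$(\det Y)^{1/4}|\theta[a,b]|$ up to a translation. We have proved the following.

\begin{theor}
The function $\Psi=u-2\pi E/N$ extends to a plurisubharmonic function on $\fH$
which is finite at every admissible point. The function
$\psi:=\Psi+{1\over 4}\log\det Y$ is invariant under $\Sp_{2g}(\mZ)$.
\label{thpsh}
\end{theor}

\section{The height of the theta cycle}

We adopt the hypotheses of \cite[Sec. 2]{MR} over the ring of integers $\CO_K$ of a
number field. Thus $\pi:\CA\to{\rm Spec}\,\CO_K$ is an abelian scheme of relative
dimension $g$, and $\Theta\subset\CA$ is a divisor which is smooth over $\CO_K$ and
defines a principal polarisation. We assume that $\Theta$ is symmetric. For each
embedding $\sigma:K\to\mC$, let $\tau_\sigma$ be a period matrix of $\CA_\sigma$.

We give $\CO(\Theta)$ the metric for which the canonical section $s_\Theta$ has norm
$(\det Y)^{1/4}|\theta[a,b]|$, up to translation. Let $\kappa$ be the pull-back of
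$\ac(\overline\CO(\Theta))$ by the zero section, and let
$\ell:=\ac(\overline\CO(\Theta))-\pi^*\kappa$. The curvature of $\ell$ is $\nu$, and
$[2]^*\ell=4\ell$ by the theorem of the cube. We give the Hodge bundle $\omega$ the
Petersson metric
$$
\Vert(2\pi i)^g\,dz_1\wedge\dots\wedge dz_g\Vert^2=\det Y.
$$
With this normalisation, Moret-Bailly's key formula \cite[Th. 3.3]{MB} (see also
\cite[Sec. 3]{MR}) reads
\begin{equation}
\adeg\kappa={1\over 2}\,\adeg\overline\omega.
\label{key}
\end{equation}

Let $p_3:=p_1+p_2$. By the first fundamental theorem of invariant theory, the
constant forms on $\mT\times\mT$ which are invariant under the symplectic group are
polynomials in the three forms $p_j^*\nu$. So
$\Omega=R(p_1^*\nu,p_2^*\nu,p_3^*\nu)$, where $R$ is a homogeneous polynomial of degree
$g$ with rational coefficients. Put
$$
\widehat R:=R(p_1^*\ell,p_2^*\ell,p_3^*\ell)\in\widehat{\rm CH}{}^g(\CA\times\CA)_\mQ.
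$$
We call {\it theta cycle} the class $Z\in{\rm CH}^g(\Theta_K\times\CA_K)_\mQ$ obtained
from $\widehat R$ by restriction. It is homologically trivial, on a variety of dimension
$2g-1$ with a smooth model. Its Beilinson--Bloch height (\cite{Be}, \cite{Bl}) is
$\langle Z,Z\rangle=\adeg(\widehat Z^2)$, where $\widehat Z$ is any arithmetic class on
$\Theta\times\CA$ which extends $Z$ and has curvature zero.

The operator called $dd^c$ in \cite{GS} is ours divided by $4\pi$. By (\ref{eqeta}) we
may therefore take $\widehat Z=\widehat R|_{\Theta\times\CA}-(0,4\pi\eta)$. The arithmetic
degree of a class $(0,\alpha)$ is ${1\over 2}\sum_\sigma\int\alpha$, so
$$
\langle Z,Z\rangle=\adeg(\widehat R^2|_{\Theta\times\CA})-(-1)^g\,2\pi\sum_\sigma E(\tau_\sigma).
$$
Since $\Theta\times\CA$ is the divisor of $p_1^*s_\Theta$, we have
$$
\adeg(\widehat R^2|_{\Theta\times\CA})=
\adeg(\widehat R^2\cdot p_1^*\ell)+\adeg(\widehat R^2\cdot p_1^*\pi^*\kappa)
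+\sum_\sigma\int\log\Vert p_1^*s_\Theta\Vert\ \Omega^2.
$$
The first term is zero: multiplication by $2$ on $\CA\times\CA$ has degree $4^{2g}$, and it
multiplies $\widehat R^2\cdot p_1^*\ell$ by $4^{2g+1}$. By (\ref{eqsquare}), the other two add
up to
$$
(-1)^gN\Big(\adeg\kappa+\sum_\sigma\big(u(\tau_\sigma)+{1\over 4}\log\det\Im\tau_\sigma\big)\Big).
$$
Together with (\ref{key}), this gives the following formula.

\begin{theor}
We have
$$
(-1)^g\langle Z,Z\rangle=N\Big({1\over 2}\,\adeg\overline\omega+\sum_{\sigma:K\to\mC}\psi(\tau_\sigma)\Big).
$$
\label{thheight}
\end{theor}

This is the analogue for theta divisors of Zhang's formula \cite{Zh}, in the case of good
reduction. Theorem \ref{thpsh} says that the metric on $\omega$ which computes this
height is semipositive.

{\bf Remark.} By \cite[Sec. 2]{MR}, the number $\adeg\overline\omega$ is determined by the
analytic torsions of the $\Theta_\sigma$. The height of $Z$ is thus a sum of analytic
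invariants of the complex theta divisors.

\section{The function $\Psi$ near the boundary}

We write
$$
\tau=\begin{pmatrix}t&\tp{c}\\ c&\tau'\end{pmatrix},\qquad y:=\Im t,\qquad Y':=\Im\tau',
$$
with $t\in\mC$, and we let $y$ tend to infinity. The functions $u$ and $E$ are invariant under
$t\mapsto t+1$, so we may assume that $0\leqslant\Re t\leqslant 1$. Put
$r:=Y'^{-1}\Im c$ and $y_0:=y-\tp{r}Y'r$. For $x=(x_1,x')\in\mR^g$ we have
$$
\tp{x}Yx=y_0x_1^2+\tp{(x'+x_1r)}Y'(x'+x_1r).
$$
Estimating the theta series term by term gives $|\theta[a,b]|=O(e^{-\pi ya_1^2})$ for
$|a_1|\leqslant 1/2$. For fixed $(c,\tau')$ we deduce that
\begin{equation}
u\leqslant-{\pi y\over 12}+O(1).
\label{equ}
\end{equation}
This estimate alone would lead to Weissauer's constant $12$. The improvement comes
from the energy.

\begin{lemma}
Fix $(c,\tau')$ such that the theta divisor $\Theta'$ of $A':=A_{\tau'}$ is smooth. When
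$y\to\infty$ with $\tau\in\fH^\circ$, we have
$$
{E(\tau)\over N}\geqslant{g-1\over 2g+1}\cdot{y\over 24}-o(y).
$$
\label{lemgrowth}
\end{lemma}
\beginProof
We first describe $\Theta_\tau$ in the open set $|a_1|<1/2$ of $\mT$. Write $z=(z_1,z')$.
The coordinates $(a_1,b_1,z')$ identify this open set with
$(-{1\over 2},{1\over 2})\times\mR/\mZ\times A'$, independently of $t$.

Put $w:=(z_1-\tp{r}z')/\sqrt{y_0}$. The metric of $A_\tau$ is the orthogonal sum of $|dw|^2$
and of the metric of $A'$. Accordingly $\nu=\nu_w+\nu'$. We have
\begin{equation}
\Im w=\sqrt{y_0}\,a_1,\qquad |da_1|^2={1\over y_0},\qquad \nu_w=(db_1+\varpi)\wedge da_1,
\label{eqw}
\end{equation}
where $\varpi$ is a constant $1$-form on $A'$. The metric lies between constant multiples of
$y^{-1}$ and of $y$ times a fixed metric.

Let $I$ be a compact interval in $(-{1\over 2},{1\over 2})$. In the expansion
$$
\theta(z,\tau)=\sum_{n\in\mZ}e^{\pi in^2t+2\pi inz_1}\,\theta(z'+nc,\tau')
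$$
we have $\Im z_1=ya_1+O(1)$ for $z'$ bounded. For $a_1\in I$, the sum of the terms with
$n\neq 0$ is therefore exponentially small in $y$, and so are its first derivatives.
As $\Theta'$ is smooth, the implicit function theorem shows that the part of
$\Theta_\tau$ lying over $I$ is an exponentially small $C^1$-perturbation of
$$
M:=I\times\mR/\mZ\times\Theta'.
$$
The integrals below can thus be computed on $M$, with an exponentially small error.

Next we choose elements of $P$. Let $P'$ be the space of real constant $(g-2)$-forms $\beta$
on $A'$ with $\nu'^2\wedge\beta=0$. These are the primitive forms of that degree, and they
satisfy $|\nu'\wedge\beta|=|\beta|$. Put
$$
\xi_\beta:={1\over\sqrt 2}\,(\nu_w-\nu')\wedge\beta.
$$
Then $\nu\wedge\xi_\beta=0$, and $\beta\mapsto\xi_\beta$ is an isometric embedding of $P'$ in $P$.
The dimensions are
$$
\dim P'=\binom{2g-2}{g-2}-\binom{2g-2}{g-4}=\binom{2g-2}{g-2}{8g-4\over(g+1)(g+2)},\qquad
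N=\binom{2g}{g}{4g+2\over(g+1)(g+2)},
$$
so that $\dim P'/N=(g-1)/(2g+1)$. Since $e_\tau$ is non-negative, it is enough to show that
$\liminf e_\tau(\xi_\beta)/y\geqslant 1/24$ when $|\beta|=1$.

We do this with a test form. The variety $\Theta'$ has dimension $g-2$. The class of
$\beta|_{\Theta'}$ is primitive, by the argument of Lemma \ref{lemadm} (i). Let $\beta_0$ be its
harmonic representative and let $J$ be the Weil operator. Weil's formula for the star of a
primitive form gives $*\beta_0=\pm J\beta_0$ on $\Theta'$ and $*\beta=\pm\nu'\wedge J\beta$ on $A'$,
with the same sign. Hence
$$
\Vert\beta_0\Vert^2=\pm\int_{\Theta'}\beta\wedge J\beta=\pm\int_{A'}\nu'\wedge\beta\wedge J\beta=1.
$$
The form $*\beta_0$ differs from $\pm J\beta|_{\Theta'}$ by an exact form. It is therefore the
restriction of a closed form $\gamma'$ on $A'$.

Let $\phi\neq 0$ be a smooth function with support in the interior of $I$, and let
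$\gamma:=\phi(a_1)\gamma'$. Only the terms containing $db_1$ contribute to an integral over $M$.
Using (\ref{eqw}) we find
$$
\int_M\xi_\beta\wedge\gamma={1\over\sqrt 2}\int\phi,\qquad
\Vert d\gamma\Vert^2_{L^2(M)}={1\over y_0}\int\phi'^2.
$$
If $d\alpha=\xi_\beta$ on $\Theta_\tau$, Stokes' formula gives
$|\int_{\Theta_\tau}\xi_\beta\wedge\gamma|\leqslant\Vert\alpha\Vert\cdot\Vert d\gamma\Vert$. By (\ref{defe}),
$$
\liminf{e_\tau(\xi_\beta)\over y}\geqslant{(\int\phi)^2\over 2\int\phi'^2}.
$$
The interval $I$ was arbitrary, so we may let $\phi$ tend to ${1\over 4}-a_1^2$ in the Sobolev
space $H^1_0(-{1\over 2},{1\over 2})$. The right-hand side then tends to
$(1/6)^2/(2/3)=1/24$.
\endProof

From now on we write $s_g:=8+4/g$. Note that
$$
{1\over 12}\Big(1+{g-1\over 2g+1}\Big)={g\over 8g+4}={1\over s_g}.
$$
Let $V$ be a relatively compact open set of pairs $(c,\tau')$, and choose $y_1$ such that
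$\tau\in\fH$ whenever $(c,\tau')\in\overline V$ and $y\geqslant y_1$.

For almost all $(c,\tau')\in V$, the divisor $\Theta'$ is smooth and $\tau\in\fH^\circ$ for all $t$
outside a discrete set. Fix such a pair. Then $\Psi$ is a subharmonic function of
$q=e^{2\pi it}$ on a punctured disc. By (\ref{equ}) and Lemma \ref{lemgrowth}, for every
$s>s_g$ the subharmonic function
$$
\Psi+{\pi y\over s}=\Psi-{1\over 2s}\log|q|
$$
is bounded above near $q=0$. By the maximum principle it is bounded by its supremum on the
circle $y=y_1$, which is bounded independently of $s$ and of the pair. We let $s$ tend
to $s_g$. The resulting inequality holds almost everywhere, hence everywhere, and we
obtain the following.

\begin{prop}
For $(c,\tau')\in V$ and $y>y_1$ we have
$$
\Psi(\tau)\leqslant-{\pi y\over s_g}+O(1).
$$
\label{propbound}
\end{prop}

\section{Modular forms of slope close to $8+4/g$}

Theorem \ref{thpsh} and Proposition \ref{propbound} say that $e^\Psi$ behaves like the absolute
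value of a modular form of weight $1/2$ and slope $s_g$. To pass to actual modular forms we
use two classical results.

(a) \cite[Th. 5.1]{Dem} Let $W$ be a complete K\"ahler manifold of dimension $d$, with K\"ahler
form $\vartheta$. Consider a line bundle on $W$ with a possibly singular hermitian metric, whose
curvature current is at least $\vartheta$. Then every square integrable $\bar\partial$-closed
$(d,1)$-form with values in this bundle is $\bar\partial$ of a square integrable $(d,0)$-form.

(b) \cite{Sk} If a plurisubharmonic function is finite at a point, then its Lelong number there is
zero, and the exponential of any negative multiple of the function is integrable near that point.

Let $\tau_0$ be admissible. We take for $W$ the quotient of $\fH$ by the principal congruence
subgroup $\Gamma(3)$, and for $\vartheta$ the curvature of the Petersson metric on $\omega$. This
K\"ahler form is complete, and $K_W\simeq\omega^{g+1}$. Let $F\subset W$ be the finite image of
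$\Sp_{2g}(\mZ)\tau_0$.

Choose a compactly supported function $\rho$ on $W$ which is smooth outside $F$ and equals
$d\log|x|^2$ in local coordinates $x$ centred at each point of $F$. Choose an integer
$l\geqslant 1$ such that the metric $\Vert\cdot\Vert^2_{\rm Pet}\,e^{-\rho}$ on $\omega^l$ has curvature at
least $\vartheta$. By Theorem \ref{thpsh}, the same is true of the metric
$$
\Vert\cdot\Vert^2_{\rm Pet}\,e^{-4k\psi-\rho}\quad{\rm on}\quad\omega^{k+l},
$$
for every $k\geqslant 1$. Note that $l$ does not depend on $k$.

By Theorem \ref{thpsh} and (b), $e^{-4k\psi}$ is integrable on a neighbourhood of $F$. Let $f_0$ be a
smooth section of $\omega^{k+l+g+1}$ with compact support in this neighbourhood, which is holomorphic
and non-zero near $F$. By (a) there is a square integrable section $f_1$ with
$\bar\partial f_1=\bar\partial f_0$. It is holomorphic near $F$. It vanishes on $F$, because $\psi$ is
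locally bounded above and $e^{-\rho}$ is not integrable at the points of $F$.

By Koecher's principle, $f:=f_0-f_1$ is a modular form of weight $k+l+g+1$ for $\Gamma(3)$. It has no
zero on $F$. Since $\rho$ is bounded above,
\begin{equation}
\int_W|f|^2\,e^{-4k\Psi}\,(\det Y)^l\ d\tau<\infty,
\label{eqL2}
\end{equation}
where $d\tau$ is the Lebesgue measure. By the invariance of $\psi$, every translate $f|\gamma$ with
$\gamma\in\Sp_{2g}(\mZ)$ has the same properties.

Write the Fourier--Jacobi expansion of $f|\gamma$ as $q^m(f_m(c,\tau')+O(q^{1/3}))$, with $f_m\neq 0$. Take
for $V$ a ball on whose closure $f_m$ does not vanish. The region
$$
(c,\tau')\in V,\qquad 0\leqslant\Re t\leqslant 1,\qquad y>y_1
$$
lies in a translate of a Siegel set, so it maps to $W$ with fibres of bounded cardinality. By
Proposition \ref{propbound}, for $y$ large the integrand of (\ref{eqL2}) is at least a positive constant
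times $\exp(4\pi y(k/s_g-m))$ on this region. Hence $m\geqslant k/s_g$.

Let $n$ be the index of $\Gamma(3)$. The product of the $n$ translates $f|\gamma$ is a modular form for
$\Sp_{2g}(\mZ)$ which does not vanish at $\tau_0$. Its weight is $n(k+l+g+1)$ and its order is at least
$nk/s_g$. It is thus a cusp form of slope at most $s_g(k+l+g+1)/k$. Letting $k$ grow, we arrive at the
main theorem.

\begin{theor}
Let $\tau_0\in\fH$ be admissible; for instance, let $A_{\tau_0}$ be Hodge generic, or the Jacobian of a
smooth curve. For every $\varepsilon>0$ there is a cusp form for $\Sp_{2g}(\mZ)$ of slope at most
$8+4/g+\varepsilon$ which does not vanish at $\tau_0$.
\label{thmain}
\end{theor}

Cusp forms of slope less than $8+4/g$ vanish on the hyperelliptic locus (\cite{Ig}, \cite{Po},
\cite{PY2}). Hence $s(\tau)=8+4/g$ at every hyperelliptic Jacobian. A very general hyperelliptic
Jacobian is Hodge generic, so the constant cannot be lowered in either of the two cases named in the
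theorem. For $g=3$ it is $28/3$, the known moving slope of the moduli space (see \cite{GIMS}).

The common zero locus of the cusp forms of slope at most $8+4/g+\varepsilon$ is an algebraic subset of
the moduli space with no Hodge generic point. Each of its components is covered by countably many
proper special subvarieties, and so lies in one of them. The same argument applies to the
non-admissible locus, which is constructible. The inequality $s(\tau)\leqslant 8+4/g$ therefore holds
outside finitely many proper special subvarieties.

We turn to slope inequalities. Let $A$ be a principally polarised abelian variety with semistable
reduction at a discrete valuation $v$. The monodromy pairing is a positive definite quadratic form
$Q_v$ on the character group $X_v$ of the toric part of the reduction. Put
$$
\delta_v:=\sup\Big\{\sum_j\alpha_j\ :\ Q_v=\sum_j\alpha_jx_j^2,\quad\alpha_j\geqslant 0,\quad
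x_j\in{\rm Hom}(X_v,\mZ)\setminus\{0\}\Big\}.
$$
This is the dyadic trace of Poor and Yuen \cite{PY1}. In toric rank one it is the order of the group of
components of the N\'eron model. For the Jacobian of a semistable curve it is at least the number of
non-separating nodes.

Let $f$ be a cusp form of weight $k$ whose Fourier coefficients lie in $\mZ$, or in $\mC$ if $v$ is a
place of a complex function field. It defines a section $f(A)$ of $\omega^k$. By the theory of
degeneration \cite[Chap. III and V]{FC}, $f(A)$ is the sum of its Fourier--Jacobi series. The terms are
indexed by half-integral forms $S'$ on ${\rm Hom}(X_v,\mZ)$. The term of index $S'$ has valuation at least
$\tr(S'Q_v)$, and it is zero unless $S'$ is a diagonal block of a matrix $S$ with $a(S)\neq 0$.

The set of these $S$ is stable under ${\rm GL}_g(\mZ)$, so $S'(x)\geqslant\mu(f)$ for every integral
$x\neq 0$. If $Q_v=\sum\alpha_jx_j^2$, then $\tr(S'Q_v)=\sum\alpha_jS'(x_j)$. Therefore
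\begin{equation}
v(f(A))\geqslant\mu(f)\,\delta_v.
\label{eqval}
\end{equation}

\begin{cor}
Let $B$ be a smooth projective complex curve. Consider a semiabelian scheme over $B$ whose generic
fibre is a principally polarised abelian variety of dimension $g$. If one of its abelian fibres is
admissible, then
$$
(8g+4)\deg\omega\geqslant g\sum_{v\in B}\delta_v.
$$
\label{corgeo}
\end{cor}
\beginProof
Apply Theorem \ref{thmain} to the admissible fibre. The form $f$ obtained gives a non-zero section of
$\omega^k$ on $B$. By (\ref{eqval}), $k\deg\omega\geqslant\mu(f)\sum_v\delta_v$. Now let $\varepsilon$ tend to $0$.
\endProof

There is equality for the Jacobians of a general pencil of curves of bidegree $(2,g+1)$ on
${\mathbb P}^1\times{\mathbb P}^1$. Such a pencil has $\deg\omega=g$ and $8g+4$ nodal fibres (see \cite{CH}).

\begin{cor}
For every $\varepsilon>0$ there is a constant $C(g,\varepsilon)$ with the following property. Let $A$ be a
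principally polarised abelian variety of dimension $g$ with semistable reduction over a number field
$K$, which is admissible under some embedding of $K$ in $\mC$. Then its Faltings height satisfies
$$
{1\over[K:\mQ]}\sum_{v\ {\rm finite}}\delta_v\log{\rm N}v\ \leqslant\
\Big(8+{4\over g}+\varepsilon\Big)\,h_{\rm Fal}(A)+C(g,\varepsilon).
$$
\label{corari}
\end{cor}
\beginProof
The forms of a given weight are spanned by those with integral Fourier coefficients \cite[Chap. V]{FC}.
The same is true of those whose order is at least a given number, since this condition is the vanishing
of certain coefficients. The moduli space is noetherian. Theorem \ref{thmain} thus provides finitely
many cusp forms with integral coefficients and slope at most $s_g+\varepsilon$, with no common zero at an
admissible point.

Let $f$ be one of them with $f(A)\neq 0$, and let $k$ be its weight. By (\ref{eqval}),
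$$
k\,\adeg\overline\omega\geqslant\mu(f)\sum_v\delta_v\log{\rm N}v-\sum_\sigma\log\Vert f(\tau_\sigma)\Vert_{\rm Pet}.
$$
The Petersson norm of a cusp form is bounded. The number $\adeg\overline\omega/[K:\mQ]$ differs from
$h_{\rm Fal}(A)$ by a constant, and the last inequality shows that it is bounded below. We may therefore
replace $k/\mu(f)$ by $s_g+\varepsilon$.
\endProof

{\bf Remark.} We have not made $C(g,\varepsilon)$ explicit. Nor do we know whether one can take
$\varepsilon=0$ in Theorem \ref{thmain} for all $g$.

\section{Appendix: a conjectural extension to indecomposable abelian varieties}

A cusp form of slope less than $12$ vanishes at every polarised product of an elliptic curve with
another abelian variety, as one sees by letting the elliptic curve vary. Theorem \ref{thmain} is thus
false without any hypothesis. We expect polarised products to be the only obstruction.

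\begin{conj}
If $\Theta_\tau$ is irreducible, then $s(\tau)\leqslant 8+4/g$.
\end{conj}

By Theorem \ref{thmain} this is true outside finitely many proper special subvarieties. It is true in
full for $g\leqslant 3$, where every indecomposable principally polarised abelian variety is a Jacobian.
Our argument gives nothing at a non-admissible point, since Lemma \ref{lembounded} does not apply there.

\end{document}
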